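\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newcommand{\kk}{\Bbbk}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tang}{T}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
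\newtheorem*{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{notation}{Notation}

\begin{document}
\title{The singular locus of a unipotent piece}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p\ge 0$. Lusztig conjectured that the unipotent pieces of $G$ are smooth, and this part of his conjectures was left open by Clarke and Premet. We show that it is false, and we determine the singular locus of every piece when $G$ is simple, of any isogeny type. Singular pieces occur for $p=2$ in types $\mathrm B_n$ ($n\ge5$), $\mathrm D_n$ ($n\ge 6$), $\mathrm E_7$ and $\mathrm E_8$, for $p=3$ in type $\mathrm E_8$, and nowhere else. The analogous conjectures for $\g=\Lie G$ and for $\g^*$ fail as well.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

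\begin{notation}
Throughout, $G$ is a connected reductive group over an algebraically closed field $\kk$ of characteristic $p\ge0$, with Lie algebra $\g$ and derived subgroup $\D G$. Locally closed subsets of varieties carry the reduced structure, and isogenies are central. We identify $\Tang_uG$ with $\g$ by right translation. A one parameter subgroup $\lambda$ grades any module $W$ on which it acts. We write $W=\bigoplus W(i)$ and $W_{\ge i}=\bigoplus_{j\ge i}W(j)$. The parabolic subgroup attached to $\lambda$ is $P(\lambda)$, and for $i\ge1$ the root subgroups of degree at least $i$ generate a subgroup $U_i(\lambda)$. For $u\in U_2(\lambda)$ we denote by $\bar u$ its image in $U_2(\lambda)/U_3(\lambda)\cong\g(2)$. Thus $u-1$ maps $W_{\ge i}$ to $W_{\ge i+2}$ and induces $\bar u\colon W(i)\to W(i+2)$. The fixed space of $u$ is $W^u$, and $J_d$ is a Jordan block of size $d$.
\end{notation}

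\subsection{}\label{pieces}
We first recall what the pieces are. Let $\lambda$ be a one parameter subgroup of $G$ given, up to conjugacy, by the weighted Dynkin diagram of a complex nilpotent orbit. The \emph{blade} $X_\lambda$ is the open subset of $U_2(\lambda)$ formed by those $u$ for which $\bar u$ is semistable under the subgroup $L^\perp(\lambda)$ of $C_G(\im\lambda)$ defined in \cite[3.1]{CP}. The corresponding \emph{unipotent piece} is
\[
H_\lambda=G\cdot X_\lambda .
\]
The nilpotent pieces $H_\lambda(\g)$ and $H_\lambda(\g^*)$ are defined in the same way. If $p$ is good then every piece is a single orbit, but in bad characteristic a piece may contain several.

Lusztig \cite[1.1]{L1} defined the pieces by means of closures and conjectured five properties $\mathfrak P_1$--$\mathfrak P_5$ for them. The description just given is due to Clarke and Premet \cite{CP}, who identified the pieces with the strata of Hesselink \cite{H1}. Their main theorem says that the blades and the pieces partition the unipotent variety, that $X_\lambda$ is a union of $U_3(\lambda)$-cosets, that the centraliser of any element of $X_\lambda$ lies in $P(\lambda)$, and that blades and pieces have polynomial point counts independent of $p$. It covers $\g$ and $\g^*$ too. A gap in the comparison with Lusztig's definition has been closed by Premet and Thomas \cite[Theorem~2]{PT}, who also treat the closure order; see \cite{Le} for a case-by-case argument. Premet \cite{P} has shown that the pieces of $\g$ agree with the Lusztig--Xue pieces in all types.

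\subsection{}\label{history}
One assertion of \cite{L1} is not covered by these results. In its original form $\mathfrak P_2$ says that $H_\lambda$ is a fibration over $G/P(\lambda)$ with fibre $X_\lambda$, and in particular that \emph{$H_\lambda$ is smooth}. The theorem of Clarke and Premet gives the set-theoretic part of this, and they record smoothness as an open problem \cite[Remark~1.4]{CP}. The natural morphism
\[
\pi\colon G\times^{P(\lambda)}X_\lambda\longrightarrow H_\lambda
\]
is bijective and has a smooth source. Maps of this kind can be inseparable (see \emph{loc.\ cit.}, and \cite{He} for a related phenomenon), but inseparability does not decide whether the target is smooth.

General linear and symplectic groups are dealt with in \cite{L1}. For special orthogonal groups it is stated without proof in \cite[1.7]{L2} that $\pi$ is an isomorphism, and smoothness is quoted in later work such as \cite{X}. We shall see that this has to be corrected. The bijectivity of $\pi$ and the point counts proved in \cite{L2} are not affected.

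\subsection{}\label{main}
Let $p=2$ and let $G$ be of type $\mathrm B_n$ or $\mathrm D_n$. We identify its unipotent elements with those of the isogenous group $\SO(V)$. By the \emph{blocks} of $u$ we mean its Jordan blocks on the $2n$-dimensional space $V/R$, where $R$ is the radical of the bilinear form. Call an odd integer $m\ge3$ \emph{critical} for $u$ if $u$ has a block of size $m$ and the number of its blocks of size greater than $m$ is odd. In exceptional groups we label classes as in \cite{LS}.

\begin{theorem}
Let $G$ be a simple algebraic group of any isogeny type. A unipotent element $u\in G$ is a singular point of its piece if and only if one of the following holds.
\begin{enumerate}[\upshape(i)]
\item $p=2$, $G$ is of type $\mathrm B_n$ or $\mathrm D_n$, and some integer is critical for $u$. If $G$ is an adjoint or half-spin group of type $\mathrm D_n$, we require in addition that $u$ have more than two blocks of odd size.
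\item $p=2$, $G$ is simply connected of type $\mathrm E_7$, and $u$ lies in the class $\mathrm A_3\mathrm A_2$.
\item $p=2$, $G$ is of type $\mathrm E_8$, and $u$ lies in one of the classes $\mathrm A_3\mathrm A_2$, $\mathrm D_4\mathrm A_2$, $\mathrm D_7(a_1)$.
\item $p=3$, $G$ is of type $\mathrm E_8$, and $u$ lies in the class $\mathrm A_7$.
\end{enumerate}
\end{theorem}

In type $\mathrm D$ the number of blocks is even, so the smallest examples in (i) have blocks $(4,3,3)$ in type $\mathrm B_5$, $(4,3,3,2)$ in $\SO_{12}$, and $(4,3,3,2,1,1)$ in $\PSO_{14}$. We therefore obtain the exact range in which smoothness can be added to the theorem of Clarke and Premet.

\begin{corollary}
All unipotent pieces of a simple group $G$ are smooth except in the following cases, in each of which some piece is singular:
\begin{enumerate}[\upshape(i)]
\item $p=2$ and $G$ is of type $\mathrm B_n$ with $n\ge5$, $\mathrm D_n$ with $n\ge7$, or $\mathrm E_8$;
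\item $p=2$ and $G$ is $\Spin_{12}$, $\SO_{12}$, or simply connected of type $\mathrm E_7$;
\item $p=3$ and $G$ is of type $\mathrm E_8$.
\end{enumerate}
\end{corollary}

A singular piece admits no flat morphism to $G/P(\lambda)$ with smooth fibres, equivariant or not, so the fibration predicted in $\mathfrak P_2$ does not exist for it. On the other hand, many pieces with several classes are smooth. This is so for all such pieces in types $\mathrm G_2$ and $\mathrm F_4$, and for the piece $\mathrm D_5\mathrm A_2$ of $\mathrm E_8$ when $p=2$.

\subsection{}\label{nilmain}
Smoothness was conjectured for nilpotent pieces as well; see \cite[Remark~1.4]{CP}.

\begin{theorem}
Let $G$ be simple. If $H_\lambda$ is singular at $u\in X_\lambda$, then $H_\lambda(\g)$ is singular at $\bar u$. In particular, each of $G$, $\g$ and $\g^*$ has a singular piece when $G$ is of type $\mathrm E_8$ and $p\in\{2,3\}$, and when $G=\SO_{2n}$, $n\ge6$ and $p=2$.
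\end{theorem}

There are further singular nilpotent pieces (Remark~\ref{converse}), and we do not classify them.

\subsection{}
Section~\ref{smoothcrit} contains two sufficient conditions for smoothness. In Section~\ref{singcrit} we give a case-free obstruction to it. The kernel of $d\pi$ produces additional tangent vectors to $H_\lambda$, and these can be incompatible with the smoothness of the fixed points of a torus. This obstruction turns out to account for all the singularities in Theorem~\ref{main}. Classical groups are treated in Sections~\ref{orth} and~\ref{isog}, exceptional groups in Section~\ref{exc}, and nilpotent pieces in Section~\ref{nil}. We use the known classification of unipotent classes, but no computer calculations.

\section{Criteria for smoothness}\label{smoothcrit}

\subsection{}\label{KR}
Fix a norm on the virtual one parameter subgroups of $G$. We use the following facts from \cite[\S4]{H1} and \cite[2.4, 3.6, 5.2]{CP}.
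\begin{enumerate}[(a)]
\item We have $u\in X_\lambda$ if and only if $\lambda$ has the least norm among the virtual one parameter subgroups $\nu$ with $u\in U_2(\nu)$. In that case $C_G(u)\subset P(\lambda)$, and the least norm is attained in every maximal torus of $P(\lambda)$.
\item The piece $H_\lambda$ is open in the closed set $G\cdot U_2(\lambda)$, and $X_\lambda=H_\lambda\cap U_2(\lambda)$. The morphism $\pi$ is finite and bijective. Hence $\dim H_\lambda=\dim\g-\dim\g(0)-\dim\g(1)$.
\end{enumerate}
Let $M$ be a connected reductive subgroup of maximal rank containing $u\in X_\lambda$ and $\im\lambda$. By (a), $u$ lies in the blade of $M$ attached to $\lambda$. If $M$ is a Levi subgroup then, conversely, every blade of $M$ lies in the blade of $G$ attached to the same $\lambda$. Indeed, for $u\in M$ the torus $Z(M)^\circ$ centralises $u$, so the least norm is attained in a maximal torus of $M$.

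There are finitely many unipotent classes, so each piece has an \emph{open class}. The piece is smooth at all points of that class.

\subsection{}\label{rank}
We shall recognise smooth points by the following observation.

\begin{lemma}
Let $H$ be an irreducible variety which is the image of a normal variety under a finite bijective morphism. If $\phi\colon Y\to H$ is a morphism whose differential at a smooth point $y$ has rank at least $\dim H$, then $H$ is smooth at $\phi(y)$.
\end{lemma}

\begin{proof}
The completed local ring $A$ of $H$ at $\phi(y)$ embeds into a completed local ring of a normal variety, so it is a domain. Choose a smooth subvariety $Y'\ni y$ of dimension $\dim H$ such that $d\phi$ is injective on $\Tang_yY'$. Then $A$ maps onto the completed local ring of $Y'$ at $y$. The two rings have the same dimension, so this map is an isomorphism.
\end{proof}

\subsection{}\label{reduce}
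The first part of the next lemma is the usual infinitesimal criterion for the smoothness of a stratum.

\begin{lemma}
The piece $H_\lambda$ is smooth at $u\in X_\lambda$ in each of the following cases.
\begin{enumerate}[\upshape(i)]
\item The map $\ad\bar u$ is injective on $\g(i)$ for all $i<0$.
\item There are a connected reductive subgroup $M$ of maximal rank containing $u$ and $\im\lambda$, and a decomposition of $M$-modules $\g=\Lie M\oplus\n$, such that the piece $H^M_\lambda$ of $M$ is smooth at $u$ and $\dim\n^u\le\dim\n(0)+\dim\n(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the conjugation map from $G\times X_\lambda$ in case (i), and from $G\times H_\lambda^M$ in case (ii). It sends a neighbourhood of $(1,u)$ into $H_\lambda$. In case (i) the image of its differential is $(\Ad u-1)\g+\g_{\ge2}$, and $\Ad u-1$ induces an injection $\g/\g_{\ge0}\to\g/\g_{\ge2}$. In case (ii) the image contains $\Tang_uH^M_\lambda\oplus(\Ad u-1)\n$. By \ref{KR}(b) the rank is at least $\dim H_\lambda$ in both cases, and Lemma~\ref{rank} applies.
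\end{proof}

\section{An obstruction to smoothness}\label{singcrit}

\subsection{}\label{obstruction}
Let $u\in X_\lambda$. An \emph{obstruction} for $u$ consists of a Levi subgroup $M$ containing $u$ and $\im\lambda$, with Lie algebra $\m$, and elements $z,y\in\g$ such that
\[
(\Ad u-1)z\in\g_{\ge2},\qquad y\in\g_{\ge2},\qquad [z,y]\in\m\setminus\Lie\D M .
\]

\begin{proposition}
If $u$ has an obstruction, then $H_\lambda$ is singular at $u$.
\end{proposition}

\begin{proof}
We first show that $[z,y]\in\Tang_uH_\lambda$. Let $A=\kk[a,b]/(a^2,b^2)$, and consider the $A$-points $g=1+az$ of $G$ and $h=1+by$ of $U_2(\lambda)$. By assumption
\[
g^{-1}ug=\big(1+a(\Ad u-1)z\big)u
\]
is an $A$-point of $U_2(\lambda)$. As $X_\lambda$ is open in $U_2(\lambda)$, we get $hg^{-1}ug\in X_\lambda(A)$. Conjugating by $g$ gives
\[
ghg^{-1}u=\big(1+by+ab[z,y]\big)u\in H_\lambda(A).
\]
The ideal $bA$ has square zero. Hence any function $f$ vanishing on $H_\lambda$ satisfies $b\,df_u(y)+ab\,df_u([z,y])=0$, which proves our claim.

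Now suppose that $H_\lambda$ is smooth at $u$, and put $S=Z(M)^\circ$. The fixed point scheme of a torus on a smooth variety is smooth \cite[Proposition~A.8.10]{CGP}. So $H_\lambda^S$ is reduced near $u$, and its tangent space is $\Tang_uH_\lambda\cap\m$. Its $\kk$-points are unipotent elements of $M$ and therefore lie in $\D M$. It follows that $\Tang_uH_\lambda\cap\m\subset\Lie\D M$, a contradiction.
\end{proof}

\subsection{}\label{tight}
Obstructions can be found by counting Jordan blocks. Let $W$ be a module for a Levi subgroup containing $u\in X_\lambda$ and $\im\lambda$. Call $W$ \emph{tight} if $(u-1)z\in W_{\ge2}$ implies $z\in W_{\ge-1}$.

\begin{lemma}
Suppose that $\bar u\colon W(-1)\to W(1)$ is bijective and that
$\dim W^u\ne\dim W(0)+\dim W(1)$. Then $W$ and $W^*$ are not both tight.
\end{lemma}

\begin{proof}
Suppose that they are. Then $W^u\subset W_{\ge-1}$, and $W^u\subset W_{\ge0}$ since $\bar u$ is injective on $W(-1)$. Let $\xi\in W^*$ vanish on $(u-1)W_{\ge0}$, so that $(u-1)\xi\in(W^*)_{\ge1}$. As $\bar u\colon W^*(-1)\to W^*(1)$ is bijective, there is $\eta\in W^*(-1)$ with $(u-1)(\xi-\eta)\in(W^*)_{\ge2}$. By tightness $\xi\in(W^*)_{\ge-1}$, that is, $\xi$ vanishes on $W_{\ge2}$. Thus $u-1$ maps $W_{\ge0}$ onto $W_{\ge2}$ with kernel $W^u$, contrary to the assumption on $\dim W^u$.
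\end{proof}

\subsection{}\label{count}
Let $M$ be a Levi subgroup containing $u\in X_\lambda$ and a maximal torus $T\supset\im\lambda$, and let $\psi$ be a character of $M$. Let $W$ and $W'$ be weight spaces of $Z(M)^\circ$ in $\g$ with opposite nonzero weights. The pairing
\begin{equation}\label{pairing}
W\times W'\longrightarrow\kk,\qquad (z,y)\longmapsto d\psi([z,y])
\end{equation}
is $M$-invariant. On root vectors $e_\alpha$, $e_{-\gamma}$ its value is $\pm\langle\psi,\alpha^\vee\rangle$ if $\alpha=\gamma$, and zero otherwise.

\begin{corollary}
If $\langle\psi,\alpha^\vee\rangle=1$ for all roots $\alpha$ of $W$, and $W$ satisfies the hypotheses of Lemma~\ref{tight}, then $u$ has an obstruction.
\end{corollary}

\begin{proof}
The pairing identifies $W'$ with $W^*$. So one of $W$, $W'$ contains an element $z\notin\g_{\ge-1}$ with $(\Ad u-1)z\in\g_{\ge2}$. The other contains $y\in\g_{\ge2}$ with $d\psi([z,y])\ne0$. Finally, $d\psi$ vanishes on $\Lie\D M$.
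\end{proof}

\section{Orthogonal groups in characteristic two}\label{orth}

\subsection{}\label{rule}
In this section and the next, $p=2$. Let $Q$ be a nondegenerate quadratic form on $V$, with polar form $\beta$ and radical $R$. We recall the classification of unipotent classes from \cite{H2} and \cite[Chapters 4 and 6]{LS}.

For a unipotent $u\in\SO(V)$, the space $V$ is an orthogonal sum of $R$ and of $u$-stable summands of two kinds. A summand $W(d)=J\oplus J^*$ consists of two totally singular Jordan blocks of size $d$. A summand $V(d)$, with $d$ even, is a single Jordan block. For an even block size $i$ put $\ve(i)=0$ if
\begin{equation}\label{eps}
\beta\big(x,(u-1)^{i-1}x\big)=0\quad\text{for all }x\in\ker(u-1)^i,
\end{equation}
and $\ve(i)=1$ otherwise. Then $\ve(i)=1$ exactly when $V(i)$ occurs. The block sizes and $\ve$ determine the $\Or(V)$-class of $u$. When $R=0$ the number of blocks is even, and if their sizes are $d_1\ge d_2\ge\cdots$ then
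\begin{equation}\label{dim}
\dim C_{\Or(V)}(u)=\sum_j(jd_j-\chi_j).
\end{equation}
Here $\chi_j=d_j/2$ if $d_j$ is even and $\ve(d_j)=0$, and $\chi_j=\lfloor d_j/2\rfloor+1$ otherwise.

When $R\ne0$ we regard $\SO(V)$ as the stabiliser in $\SO(\hat V)$ of a vector $r$ with $Q(r)=1$, where $\dim\hat V=\dim V+1$, $V=r^\perp$ and $R=\kk r$. Write $V=V_1\perp R$ with $V_1$ stable under $u$. Then $u$ acts on the plane $V_1^\perp\subset\hat V$ trivially if it has an even number of blocks, and as the reflection in $r$ otherwise. When $R=0$ we put $\hat V=V$.

The distribution of classes into pieces is given by Xue \cite[2.5, 4.1]{X}; her pieces are ours by \cite[Remark~7.3]{CP}. In terms of bipartitions $(a,b)$, one passes to the open class by replacing $(b_i,a_{i+1})$ with $(b_i+1,a_{i+1}-1)$ whenever $a_{i+1}-b_i$ lies in $\{1,2\}$ (type $\mathrm B$) or in $\{3,4\}$ (type $\mathrm D$). The dictionary of \cite[2.5]{X} turns this into the following rule.
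\begin{itemize}
\item[$(*)$] The open class in the piece of $u$ is obtained by making the following change for each block size $m$ of $u$ such that an odd number of blocks are larger than $m$. If $m$ is even, set $\ve(m)=1$. If $m$ is odd, replace two blocks of size $m$ by blocks of sizes $m+1$ and $m-1$, and set $\ve(m\pm1)=1$.
\end{itemize}
A block of size $0$ is discarded. The case $m=1$ can arise only in type $\mathrm B$.

\subsection{}\label{odd}
The next fact is part of Lusztig's description of the pieces \cite[1.3]{L2}. It also follows directly from our definition.

\begin{lemma}
If $u\in X_\lambda$ and $m>0$ is odd, then $\bar u^m$ is a bijection from the degree $-m$ part of $V$ to the degree $m$ part, and these spaces have even dimension.
\end{lemma}

\begin{proof}
Both statements hold in characteristic zero by $\mathfrak{sl}_2$-theory, and the dimensions do not depend on the field. The semistable vectors of $\g(2)$ are the points of an open subscheme $\mathcal X$ of an affine space over $\BZ$ \cite[4.2, 5.2]{CP}. The determinant of our map is a function on $\mathcal X$ with no zeros in characteristic zero. Its zero set has pure codimension one, so it is a union of fibres of $\mathcal X\to\operatorname{Spec}\BZ$. But the determinant is not identically zero in characteristic $2$. Indeed, some element of $\g(2)$ acts on the odd degree part of $V$ as a sum of dual pairs of Jordan blocks, each graded symmetrically about $0$.
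\end{proof}

\subsection{}\label{orthsing}
We can now produce the singular points.

\begin{proposition}
In case \textup{(i)} of Theorem~\ref{main} the element $u$ has an obstruction.
\end{proposition}

\begin{proof}
Let $m$ be critical. If $G$ is $\SO(V)$ or $\Spin(V)$, write $V=(J\oplus J^*)\perp V'$ with $J\cong J_m$. Let $M$ be the Levi subgroup corresponding to $\GL(J)\times\SO(V')$, and let $\psi=\det_J$. For the other groups write
\[
V=(J\oplus J^*)\perp(J'\oplus J'^*)\perp V',
\]
where $J'$ is another block of odd size. Let $M$ correspond to $\GL(J)\times\GL(J')\times\SO(V')$, and let $\psi=\det_J\det_{J'}$. This weight lies in the root lattice because $\dim J+\dim J'$ is even, so it is a character of $M$.

By \ref{KR} we may take $u\in X_\lambda$ with $\im\lambda\subset M$, and $\lambda$ is then computed factor by factor. In particular $J$ has degrees $1-m,3-m,\dots,m-1$, and
\begin{equation}\label{Jinj}
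u-1\colon J/J_{\ge0}\longrightarrow J/J_{\ge2}\quad\text{is injective.}
\end{equation}
The modules $J\otimes V'$ and $J^*\otimes V'$ are opposite weight spaces of $Z(M)^\circ$ in $\g$. The roots $\alpha$ of the first satisfy $\langle\psi,\alpha^\vee\rangle=1$, apart from the short roots in type $\mathrm B$. These give the value $2$, and their root vectors span $J\otimes R$. So the kernels of the pairing \eqref{pairing} are $J\otimes R$ and $J^*\otimes R$.

Suppose that $u$ has no obstruction. We claim that $W=J\otimes\hat V'$ is tight. Let $(u-1)z\in W_{\ge2}$. The quotient $W/(J\otimes V')$ is $0$ or $J$. By \eqref{Jinj} we may therefore subtract an element of $W_{\ge0}$ and assume that $z\in J\otimes V'$. As there is no obstruction, $z$ is orthogonal to $(J^*\otimes V')_{\ge2}$. So $z=z_1+z_2$ with $z_1\in W_{\ge-1}$ and $z_2\in J\otimes R$. Then $(u-1)z_2\in(J\otimes R)_{\ge1}=(J\otimes R)_{\ge2}$, and \eqref{Jinj} gives $z_2\in W_{\ge0}$. This proves the claim. In the same way $W^*=J^*\otimes\hat V'$ is tight.

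It remains to check the hypotheses of Lemma~\ref{tight}. Regard $W$ as $\Hom(J^*,\hat V')$ and evaluate at a generator of $J^*$ of degree $1-m$. This identifies the kernel of $\bar u$ on $W(-1)$ with that of $\bar u^m$ on $\hat V'(-m)$, which is zero by Lemma~\ref{odd}. Hence $\bar u\colon W(-1)\to W(1)$ is bijective. Next,
\[
\dim W(0)+\dim W(1)=\sum_{i=1-m}^m\dim\hat V'(i)\equiv\dim\hat V'(0)+\dim\hat V'(m)\equiv0\pmod 2 .
\]
The same evaluation identifies $W^u$ with the kernel of $(u-1)^m$ on $\hat V'$. This has dimension $\dim\hat V'-\sum(d-m)$, where the sum runs over the blocks of $u$ on $V'$ of size $d>m$. Their number is odd, and those of odd size come in pairs. So $\dim W^u$ is odd, and Lemma~\ref{tight} gives a contradiction.
\end{proof}

\subsection{}\label{forms}
To prove smoothness we fix the linear map and vary the form, a point of view which goes back to Wall \cite{W}. Let $\cQ$ be the variety of nondegenerate quadratic forms on $V$. The group $\Gamma=\GL(V)\times\kk^\times$ acts on it transitively, the second factor by scaling. The orbit map is smooth, because the forms $\beta(x,gx)$ with $g\in\mathfrak{gl}(V)$ are all the quadratic forms vanishing on $R$. Let $\Gamma$ act on $\GL(V)$ by conjugation. If $Y\subset\GL(V)\times\cQ$ is a $\Gamma$-stable subvariety with schematic fibre $Y_Q$ over $Q$, then by base change
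\begin{equation}\label{fibre}
\Gamma\times Y_Q\longrightarrow Y\quad\text{is smooth and surjective.}
\end{equation}

Let $I$ be a set of even integers and let $v\in\GL(V)$ be unipotent. Denote by $E_I(v)$ the set of $v$-invariant quadratic forms whose polar forms satisfy \eqref{eps}, with $v$ in place of $u$, for all $i\in I$. The point is that $E_I(v)$ is a \emph{vector space}.

\begin{lemma}
Let $\cO$ be a unipotent class of $\SO(V)$.
\begin{enumerate}[\upshape(i)]
\item The closure $\ov\cO$ is smooth at each element which has the same Jordan type on $V$ as $\cO$.
\item Suppose that $R\ne0$ and that the elements of $\cO$ have an even number of blocks. Then $\ov\cO$ is smooth at each element which has the same Jordan type on $\hat V$ as $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the elements in question form an open subset of $\ov\cO$. Let $I$ be the set of even block sizes of $\cO$ with $\ve=0$.

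(i) Let $C$ be the $\GL(V)$-class containing $\cO$. The variety
\[
Y=\{(v,Q')\mid v\in C,\ Q'\in E_I(v)\cap\cQ\}
\]
is open in a vector bundle over $C$, so it is smooth and irreducible. By \eqref{fibre}, $Y_Q$ is smooth. It is closed in $C$. It contains $\cO$ as an open subset, since the conditions $\ve(i)=1$ for $i\notin I$ are open. Hence $\ov\cO\cap C$ is a connected component of $Y_Q$.

(ii) Form the variety $Y$ as in (i), but for the space $\hat V$. Let $Y'$ be the set of triples $(v,Q',r')$ with $(v,Q')\in Y$, $vr'=r'$ and $Q'(r')=1$. It is a level set of the function $Q'(r')$ on a vector bundle over $Y$. Scaling $Q'$ shows that the differential of this function vanishes nowhere on $Y'$, so $Y'$ is smooth. The group $\GL(\hat V)$ acts transitively on the pairs $(Q',r')$ with $Q'(r')=1$, and the orbit map is smooth because $\mathfrak{so}(\hat V)r=r^\perp$. As in \eqref{fibre}, the fibre $F$ of $Y'$ over $(Q,r)$ is smooth.

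Now $F$ contains $\cO$ and is closed in the set of elements of $\SO(V)$ with the given Jordan type on $\hat V$. The condition $r\notin(v-1)\hat V$ is open on $F$. By \ref{rule} it implies that $v$ has the same block sizes as $\cO$, and that $\ve$ is the same on $V$ as on $\hat V$. So $\cO$ is open in $F$, and we conclude as before.
\end{proof}

\begin{corollary}
If no integer is critical for $u\in\SO(V)$, then the piece of $u$ is smooth at $u$.
\end{corollary}

\begin{proof}
The piece is open in the closure of its open class $\cO$. If $(*)$ does not change the block sizes, use (i). Otherwise $R\ne0$, the element $u$ has an odd number of blocks, and the only change in the sizes is from $(1,1)$ to $(2)$. On passing from $V/R$ to $\hat V$, the element $u$ acquires a block $J_2$ while $\cO$ acquires two blocks $J_1$. So (ii) applies.
\end{proof}

\section{Isogenies}\label{isog}

\subsection{}\label{mu2}
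An isogeny induces bijections between pieces, but these need not be isomorphisms. Let $Z\cong\mu_2$ be a central subgroup scheme of $G$. Let $H$ be the piece of $u\in G$, and let $H'$ be the piece of its image $u'\in G/Z$. Stability under $Z$ will refer to translation and is meant scheme-theoretically. If the open class of $H$ is $Z$-stable then so is $H$, and $H\to H'=H/Z$ is a $Z$-torsor.

\begin{lemma}
\begin{enumerate}[\upshape(i)]
\item Suppose that $H$ is $Z$-stable or that $\Lie Z\not\subset\Tang_uH$. If $H$ is smooth at $u$, then $H'$ is smooth at $u'$.
\item Suppose that the class of $u$ is $Z$-stable. If $H'$ is smooth at $u'$, then $H$ is smooth at $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the first case regularity descends along the faithfully flat map $H\to H'$. In the second case apply Lemma~\ref{rank} to this map.

(ii) The schematic preimage $\tilde H$ of $H'$ in $G$ is flat over $H'$. Near $u'$ the class of $u'$ is cut out in $H'$ by a regular sequence. The pull-back of this sequence is regular on $\tilde H$, and by $Z$-stability it cuts out the class of $u$, which is smooth. So $\tilde H$ is regular at $u$. In particular it is reduced there, and it coincides with $H$ near $u$.
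\end{proof}

\subsection{}\label{scalars}
Let $\dim V$ be even, and let $Z=\mu_2$ consist of scalars. Let $C$ be the $\GL(V)$-class of a unipotent element $v$. If all blocks of $v$ have even size, then $C$ is $Z$-stable. Indeed, if $d$ is even and $\zeta^2=1$, then $\zeta J_d$ is cyclic with characteristic polynomial $(t-\zeta)^d=(t-1)^d$. If some block has odd size, then $\Lie Z\not\subset\Tang_vC$, because the trace on that block vanishes on $(\Ad v-1)\mathfrak{gl}(V)$ but not on the identity.

A unipotent class of $\SO(V)$ whose blocks all have even size is also $Z$-stable. It is enough to check this on each summand. For $W(d)$ we use the group $\GL(J)$. For $V(d)$ the proof of Lemma~\ref{forms}(i), with $I=\emptyset$, shows that the schematic intersection of the orthogonal group with the linear class of $J_d$ is smooth. This intersection is $Z$-stable, and it is the class of $V(d)$.

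The pieces of $\Sp(V)$ are the nonempty sets $C\cap\Sp(V)$; see \cite{L1} and \cite[2.7]{X}. The same proof, with alternating forms in place of quadratic ones, shows that these intersections are smooth as schemes. Lemma~\ref{mu2}(i) and Corollary~\ref{forms} now give the following.

\begin{proposition}
All pieces of $\PSp(V)$ are smooth. If no integer is critical for $u\in\PSO(V)$, then the piece of $u$ is smooth at $u$.
\end{proposition}

\subsection{}\label{two}
We come to the case in which dividing by $Z$ removes a singularity. The family used below is modelled on the transverse slice to a minimal degeneration of type $\mathrm A_1$; cf.\ \cite{KP}.

\begin{proposition}
Let $\dim V$ be even, and suppose that $u\in\SO(V)$ has exactly two blocks of odd size. Then the image of $u$ in $\PSO(V)$ is a smooth point of its piece.
\end{proposition}

\begin{proof}
Let $m$ be the size of the two odd blocks. By Proposition~\ref{scalars} we may assume that $m$ is critical. Let $\cO$ be the open class in the piece of $u$, and let $C\supset\cO$ and $C_0\ni u$ be the $\GL(V)$-classes. By $(*)$, the Jordan type of $C$ is obtained from that of $C_0$ by replacing $(m,m)$ with $(m+1,m-1)$. So $C_0$ has codimension $2$ in $\ov C$, and $C^+=C\cup C_0$ is open in $\ov C$. It is normal by \cite{D}. All blocks of $C$ have even size, so $C^+$ and $\ov\cO$ are $Z$-stable.

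We first show that $C^+/Z\subset\GL(V)/Z$ is smooth. Consider the $\kk[x,y,t]$-module which is the direct sum of the cokernel of
\[
(t^2+xy)^{(m-1)/2}\begin{bmatrix}t&x\\y&t\end{bmatrix}
\]
and of the modules $\kk[x,y,t]/(t^2+xy)^{d/2}$, one for each even block $J_d$ of $u$. It is free over $\kk[x,y]$ with a monomial basis. Let $N(x,y)$ be the matrix of $t$ in this basis. Its only eigenvalue is $\sqrt{xy}$. Its Jordan type is that of $C_0$ at the origin and that of $C$ elsewhere. Squaring identifies $\mathbb G_m/Z$ with $\mathbb G_m$, so
\[
\phi(x,y)=(1+xy)^{-1/2}\big(1+N(x,y)\big)
\]
is a well-defined morphism from $\{xy\ne1\}$ to $C^+/Z$. The scalar factor has zero differential at the origin.

Let $\theta_1,\theta_2$ be the two endomorphisms which send the monomial basis of one block of size $m$ to that of the other and kill all remaining basis vectors. They commute with $v_0=1+N(0,0)$. The linear forms $\tr(\theta_i\,\cdot\,)$ vanish on the matrices tangent at $v_0$ to $C_0$ or to $Zv_0$. They are independent on the span of $\partial_xN(0,0)$ and $\partial_yN(0,0)$, since each of these derivatives sends the last basis vector of one block to the last basis vector of the other. Moreover $\Lie Z\not\subset\Tang_{v_0}C_0$ by \ref{scalars}. Hence the map $(g,x,y)\mapsto g\phi(x,y)g^{-1}$ has rank at least $\dim C_0+2=\dim C$ at $(1,0,0)$. By Lemma~\ref{rank} and homogeneity, $C^+/Z$ is smooth.

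Next let $I$ be the set of even block sizes of $\cO$ with $\ve=0$. By $(*)$ it contains neither $m+1$ nor $m-1$. For even $i$ the spaces $\ker(v-1)^i$ have constant dimension on $C^+$, so the $E_I(v)$ are the kernels of a map of vector bundles on $C^+$. For $v\in C^+$ the nondegenerate forms in $E_I(v)$ with $\ve=1$ outside $I$ make up a nonempty open subset, which is a single orbit of $C_{\GL(V)}(v)$. This group has dimension $\sum(2j-1)d_j$, so \eqref{dim} gives
\[
\dim E_I(v)=\sum_j\big((j-1)d_j+\chi_j\big).
\]
Replacing $(m,m)$ with $(m+1,m-1)$ lowers $\sum(j-1)d_j$ by one and raises $\sum\chi_j$ by one. So the $E_I(v)$ form a vector bundle over $C^+$.

Let $Y$ be the open subset of this bundle where the form is nondegenerate. Then $Y_Q=\ov\cO\cap C^+$; note that $\cO$ is stable under $\Or(V)$, as it has a summand $V(m+1)$. By \eqref{fibre} the conjugation map $\Gamma\times Y_Q\to C^+$ is smooth. It is $Z$-equivariant and $Z$ acts freely, so $\Gamma\times(Y_Q/Z)\to C^+/Z$ is smooth as well. Hence $Y_Q/Z$ is smooth. It coincides with the piece of $\PSO(V)$ near the image of $u$.
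\end{proof}

\begin{rmk}
The smooth map $\Gamma\times Y_Q\to C^+$ shows that the piece of $\SO(V)$ at $u$ is smoothly equivalent to $\ov C$ at a point of $C_0$, where $\ov C$ is singular. For the element with blocks $(4,3,3,2)$ of $\SO_{12}$ this confirms the failure of Lusztig's conjecture independently of Section~\ref{singcrit}.
\end{rmk}

\subsection{}\label{classical}
It remains to pass to the spin and half-spin groups.

\begin{proposition}
Theorem~\ref{main} holds for all simple groups of classical type.
\end{proposition}

\begin{proof}
In type $\mathrm A$, and in good characteristic, every piece is a single class. Type $\mathrm C$ was settled in \ref{scalars}. In types $\mathrm B$ and $\mathrm D$ the elements listed in the theorem are singular points, by Propositions~\ref{obstruction} and~\ref{orthsing}. For $\SO(V)$ and $\PSO(V)$ all other elements are smooth points, by Corollary~\ref{forms} and Propositions~\ref{scalars} and~\ref{two}.

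Let $u\in\Spin(V)$ lie outside the open class of its piece. By $(*)$ some block size has odd multiplicity, so $V=V_1\perp V_2$ with $V_1=V(d)$. In the Clifford algebra $u=u_1u_2$, where $u_i$ comes from $V_i$ and $u_1$ is odd. The group $\SO(V)$ acts on $\Spin(V)$ and preserves the class of $u$. A point $\zeta$ of the scalar subgroup $\mu_2\subset\SO(V_1)$ sends $u$ to $\zeta u$. So the class of $u$ is stable under the kernel $Z_0$ of $\Spin(V)\to\SO(V)$. By Lemma~\ref{mu2}(ii), smoothness at $u$ passes from $\SO(V)$ to $\Spin(V)$. As $Z_0$ maps isomorphically onto the centre of a half-spin group, it also passes from $\PSO(V)$ to the half-spin groups.
\end{proof}

\section{Exceptional groups}\label{exc}

\subsection{}\label{list}
By \cite[Tables 22.1.1--22.1.5]{LS}, an exceptional group has as many unipotent classes as pieces unless it appears in the table below. In those cases the excess equals the number of classes listed, and each listed class has smaller dimension than the complex class with the same label.
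\[
\begin{array}{c|c|l}
G&p&\text{classes}\\ \hline
\mathrm G_2&3&\tilde{\mathrm A}_1\\
\mathrm F_4&2&\tilde{\mathrm A}_1,\ \mathrm B_2,\ \tilde{\mathrm A}_2\mathrm A_1,\ \mathrm C_3(a_1)\\
\mathrm E_7&2&\mathrm A_3\mathrm A_2\\
\mathrm E_8&2&\mathrm A_3\mathrm A_2,\ \mathrm D_4\mathrm A_2,\ \mathrm D_5\mathrm A_2,\ \mathrm D_7(a_1)\\
\mathrm E_8&3&\mathrm A_7
\end{array}
\]
The class $\mathrm C_3(a_1)$ contains the regular unipotent elements of the subgroup $\Sp_4\times\Sp_2$ of a Levi subgroup of type $\mathrm C_3$. The class $\mathrm D_7(a_1)$ contains the element $V(10)\perp V(4)$ of a Levi subgroup of type $\mathrm D_7$, whose piece there has the partition $(11,3)$. Each of the others contains the regular unipotent elements of the Levi subgroup named by its label.

By \ref{KR}, each listed class lies in the piece with the same label. It is not open there, by dimension. By counting, all other classes are open in their pieces. So only these eleven classes need attention. We number simple roots as in Bourbaki.

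\subsection{}\label{excsing}
We begin with the singular cases.

\begin{proposition}
In cases \textup{(ii)--(iv)} of Theorem~\ref{main} the element $u$ has an obstruction.
\end{proposition}

\begin{proof}
Here $G$ is simply connected. The classes $\mathrm A_3\mathrm A_2$ and $\mathrm D_4\mathrm A_2$ meet Levi subgroups with derived groups $\Spin_{12}$ and $\Spin_{14}$ in elements with blocks $(4,3,3,2)$ and $(6,3,3,2)$. Proposition~\ref{orthsing} gives obstructions in these groups. On enlarging $M$ by a central torus they become obstructions in $G$.

For the other two classes let $M$ be the maximal Levi subgroup of $\mathrm E_8$ of type $\mathrm D_7$ or $\mathrm A_7$. Let $\psi$ be the corresponding fundamental weight, and let $W$ be the sum of the root spaces with $\langle\psi,\alpha^\vee\rangle=1$. We verify the hypotheses of Corollary~\ref{count}.

\emph{The class $\mathrm D_7(a_1)$, $p=2$.} Here $W$ is a half-spin module, and its degrees are the $64$ numbers $\pm5\pm4\pm3\pm2\pm1\pm1$. So $W(\pm1)=0$ and $\dim W(0)=6$. Let $S_1^\pm$ and $S_2^\pm$ be the half-spin modules belonging to $V(10)$ and $V(4)$, labelled so that
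\[
W=(S_1^+\otimes S_2^+)\oplus(S_1^-\otimes S_2^-).
\]
As $u$ interchanges the two summands, $W^u\cong(S_1^+\otimes S_2^+)^{u^2}$. On $V(10)$ the element $u^2$ has blocks $(5,5)$, so it is regular in a subgroup $\SL_5$. Up to duality, this subgroup acts on $S_1^+$ as on $\bigwedge^0\kk^5\oplus\bigwedge^2\kk^5\oplus\bigwedge^4\kk^5$. In characteristic zero the Jordan type of this module is $(7,5,3,1)$, and a unipotent element of $\SL_2$ acts on $S_2^+$. By semicontinuity $\dim W^u\ge2+2+2+1=7$.

\emph{The class $\mathrm A_7$, $p=3$.} Here $W=\bigwedge^3\kk^8$. Choose a basis $v_1,\dots,v_8$ with $\bar uv_i=v_{i+1}$, and write $[ijl]=v_i\wedge v_j\wedge v_l$. The spaces $W(\pm1)$ have dimension $6$, we have $W(0)=0$, and $\bar u\colon W(-1)\to W(1)$ is given by
\begin{align*}
[238]&\mapsto[248],& [247]&\mapsto[347]+[257]+[248],\\
[148]&\mapsto[158]+[248],& [256]&\mapsto[356]+[257],\\
[157]&\mapsto[167]+[158]+[257],& [346]&\mapsto[356]+[347].
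\end{align*}
Its determinant is $\pm2\ne0$. Finally $u^9=1$, so $\dim W^u\ge56/9>6$.
\end{proof}

\subsection{}\label{excsmooth}
The next result completes the proof of Theorem~\ref{main}.

\begin{proposition}
In all remaining cases of \ref{list} the piece is smooth at $u$.
\end{proposition}

\begin{proof}
For two classes we use Lemma~\ref{reduce}(i).

\emph{The class $\tilde{\mathrm A}_1$ of $\mathrm G_2$, $p=3$.} Here $\bar u=e_\alpha$ with $\alpha$ short, and $\lambda=\alpha^\vee$. We have $[e_\alpha,e_{-\alpha}]\ne0$. On the root vectors of degrees $-3$ and $-1$ the structure constants of $\ad e_\alpha$ are $\pm1$ and $\pm2$.

\emph{The class $\tilde{\mathrm A}_2\mathrm A_1$ of $\mathrm F_4$, $p=2$.} Here $\bar u=e_{\alpha_1}+e'$ with $e'=e_{\alpha_3}+e_{\alpha_4}$. Decompose $\g$ according to the coefficient $j$ of $\alpha_2$. For $j=0$ the required injectivity holds because the simple coroots are linearly independent in $\g$. For $j=\pm3$ we get the natural module $\kk^2$ of the factor $\mathrm A_1$, where it is clear. For $j=\pm2$ and $j=\pm1$ we get modules of the form $W$ and $\kk^2\otimes W$ respectively, where $W$ is a module for $\tilde{\mathrm A}_2$ with degrees $-4,-2,0,0,2,4$.

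A structure constant of $\mathrm F_4$ is even exactly when two short roots add up to a long one. The lowest root $\gamma$ of each $W$ is long. So, after interchanging $\alpha_3$ and $\alpha_4$ if necessary, $\ad e'$ acts by
\[
e_\gamma\mapsto e_{\gamma+\alpha_3}\mapsto e_{\gamma+\alpha_3+\alpha_4}\mapsto e_{\gamma+2\alpha_3+\alpha_4}.
\]
Thus $(\ad e')^2$ is injective on $W(-4)\oplus W(-2)$. This settles $j=\pm2$. It also settles $j=\pm1$, since the kernel of $\bar u$ on $(\kk^2\otimes W)(i)$ is isomorphic to that of $(\ad e')^2$ on $W(i-1)$.

For the other classes $p=2$, and we use Lemma~\ref{reduce}(ii). By $\mathfrak{sl}_2$-theory, $\dim\n(0)+\dim\n(1)$ is the value of $\dim\n^u$ in characteristic zero. Recall that $\dim(J_a\otimes J_b)^u=\min(a,b)$ in every characteristic.

\emph{The classes $\tilde{\mathrm A}_1$, $\mathrm B_2$, $\mathrm C_3(a_1)$ of $\mathrm F_4$.} These contain regular unipotent elements of the subsystem subgroups $\mathrm B_1$, $\mathrm B_2$, $\mathrm B_2\mathrm A_1$ of $M=\Spin_9$. All pieces of $M$ are smooth by Proposition~\ref{classical}. The module $\n$ is the spin module. On it the three elements act as $8J_2$, $4J_4$ and $J_4\otimes(J_2\oplus2J_1)$, in every characteristic. So $\dim\n^u$ has its characteristic zero value.

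\emph{The class $\mathrm A_3\mathrm A_2$ of the adjoint group of type $\mathrm E_7$.} Let $M$ be a Levi subgroup of type $\mathrm D_6$. As a $\D M$-module, $\n$ is the sum of two copies of a half-spin module and two trivial modules. Since $G$ is adjoint, $\D M$ is a half-spin group. The blocks of $u$ are $(4,3,3,2)$, so its piece in $M$ is smooth at $u$ by Proposition~\ref{classical}. Restricting to $\mathrm D_3\mathrm D_3$ shows that, in every characteristic, $\n$ is the sum of $2J_1$ and four copies of $J_4\otimes(J_3\oplus J_1)$. Again $\dim\n^u$ has its characteristic zero value.

\emph{The class $\mathrm D_5\mathrm A_2$ of $\mathrm E_8$.} Let $M$ be the half-spin subgroup of type $\mathrm D_8$. We have $\mathrm D_5\mathrm A_2\subset\mathrm D_5\mathrm D_3\subset\mathrm D_8$, and the blocks of $u$ are $(8,3,3,2)$. So the piece of $M$ is smooth at $u$ by Proposition~\ref{classical}. Under $u$ the module $\n$ is $(S\oplus S^*)\otimes(J_3\oplus J_1)$, where $S$ is a half-spin module for $\mathrm D_5$. In characteristic zero $S=J_{11}\oplus J_5$, so $\dim\n(0)+\dim\n(1)=16$.

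The nonzero graded components of $S$ have dimensions $1,1,1,2,2,2,2,2,1,1,1$. The weight diagram of this minuscule module shows that $\bar u$ has maximal rank between consecutive components, the four $2\times2$ matrices being triangular with diagonal entries $\pm1$. Hence $u$ has at most two Jordan blocks on each of $S$ and $S^*$, and $\dim\n^u\le4\cdot(3+1)=16$.
\end{proof}

\section{Nilpotent pieces in $\g$ and $\g^*$}\label{nil}

\subsection{}
Proposition~\ref{obstruction} holds for an element $e$ of a blade of $\g$, if we require $e\in\m$ and $[e,z]\in\g_{\ge2}$ in the definition of an obstruction. Indeed, in the notation of its proof,
\[
(\Ad g)\big((\Ad g^{-1})e+by\big)=e+by+ab[z,y]
\]
is an $A$-point of $H_\lambda(\g)$, and the nilpotent elements of $\m$ lie in $\Lie\D M$.

\begin{proof}[Proof of Theorem~\ref{nilmain}]
Suppose that $H_\lambda$ is singular at $u\in X_\lambda$. By Theorem~\ref{main}, $u$ has one of the obstructions $(M,z,y)$ found in \ref{orthsing} and \ref{excsing}. Thus $z$ and $y$ lie in opposite weight spaces of $Z(M)^\circ$ and pair nontrivially under \eqref{pairing}. The element $e=\bar u$ lies in $\m$ and in the blade of $\g$ attached to $\lambda$.

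The lowest homogeneous component $z_0$ of $z$ has degree $i\le-2$, and $[e,z_0]=0$. It does not lie in the kernel of \eqref{pairing}. Indeed, this kernel is zero except in type $\mathrm B$, where it is $J\otimes R$ or $J^*\otimes R$, and $\ad e$ is injective on the negative degree parts of these spaces. So the opposite weight space contains $y_0\in\g(-i)$ with $d\psi([z_0,y_0])\ne0$. Then $(M,z_0,y_0)$ is an obstruction for $e$.

The last assertion of the theorem follows because $\g\cong\g^*$ as $G$-modules in type $\mathrm E_8$, and also for $G=\SO_{2n}$, where $\g\cong\bigwedge^2V$.
\end{proof}

\subsection{}\label{converse}
We end with an example showing that $\g$ can have more singular pieces than $G$.

\begin{rmk}
Let $p=2$ and let $G$ be simply connected of type $\mathrm E_7$. The unipotent piece $\mathrm A_6$ is a single class. Let $e$ be the sum of the simple root vectors of the Levi subgroup of type $\mathrm A_6$, and let $\psi$ be the corresponding fundamental weight. The root vectors with $\langle\psi,\alpha^\vee\rangle=1$ span $\bigwedge^3\kk^7$. In the notation of \ref{excsing}, the vector
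\[
[127]+[136]+[145]+[235]
\]
has degree $-4$ and is killed by $e$. So $e$ has an obstruction, and the nilpotent piece $\mathrm A_6$ is singular.
\end{rmk}

\end{document}
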